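\documentclass[a4paper,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{setx}[thmx]{Setup}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Knum}{K_{\mathrm{num}}}
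\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}

\title[Spherical Twists for Noether--Lefschetz Surfaces]{Spherical Twists for Noether--Lefschetz Surfaces and Infinite Generation on Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that the group of derived autoequivalences of a complex projective Calabi--Yau threefold is never finitely generated, and that its space of stability conditions, when non-empty, has infinitely many connected components. Both results come from twists around line bundles on Noether--Lefschetz surfaces. By lifting such a line bundle from characteristic $p$ as a twisted sheaf, we obtain spherical objects whose supports lie in a single linear system but have arbitrarily many Galois conjugates. No genericity is required, so the results apply to every smooth quintic and to rigid threefolds.
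\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic question about the group $\Aut \Db(X)$ of derived autoequivalences of a smooth projective variety is whether, modulo its continuous part, it is finitely generated. The answer is yes when $\pm K_X$ is ample \cite{BO}, and for abelian varieties \cite{Or2}. For K3 surfaces finite generation is predicted by Bridgeland's conjecture \cite{Br2}, which Bayer and Bridgeland proved in Picard rank one \cite{BB}. In that case the group is essentially the fundamental group of the moduli space of the mirror.

For Calabi--Yau threefolds, mirror symmetry again suggests a finitely generated group of monodromy autoequivalences \cite[\S 1]{ST}. Many further autoequivalences have been constructed, mostly as spherical twists \cite{ST, Toda}. However, as far as we know, it has not been decided for any such threefold whether finitely many autoequivalences generate the rest. We decide this for all of them.

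\begin{setx} \label{setup intro}
Let $X$ be a smooth connected complex projective threefold with $\omega_X \cong \cO_X$ and $H^1(X, \cO_X) = 0$.
\end{setx}

Here also $H^0(X, T_X) = 0$, so $\Aut \Db(X)$ has no continuous part.

\subsection{Autoequivalence groups}

Write $T_E$ for the twist around a spherical object $E$. The main result is the following.

\begin{thmx}[\ref{not fg}] \label{intro not fg}
Under Setup \ref{setup intro}, the group $\Aut \Db(X)$ is not finitely generated. More precisely, given any finitely generated subgroup $G$, there are spherical sheaves $E$ and $E'$ such that $T_{E'}^{-1} T_E$ acts trivially on $H^*(X, \Q)$ and does not lie in $G$.
\end{thmx}

Hence neither the subgroup generated by spherical twists, nor the kernel of the action on cohomology, is contained in a finitely generated subgroup.

\subsection{Stability manifolds}

The same spherical sheaves settle the connectedness problem for the space $\Stab(X)$ of numerical stability conditions on an arbitrary Calabi--Yau threefold.

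\begin{thmx}[\ref{components}] \label{intro stab}
Under Setup \ref{setup intro}, if $\Stab(X)$ is non-empty then it has infinitely many connected components.
\end{thmx}

By \cite{Li}, this applies to every smooth quintic. Disconnectedness for a very general quintic is a recent theorem of Nordskova \cite{No}.

\subsection{Rigid pairs}

Our construction shares one step with the way Godinho \cite[\S 3.3]{Go} constructs twists for a three-dimensional Gorenstein order $A$. If $B = A/I$ is a finite dimensional quotient by an idempotent ideal, then $\Ext^1_A(B,B) = \Hom_A(I, B)$ vanishes. Serre duality then kills $\Ext^2_A(B,B)$, and under suitable hypotheses on $B$ restriction of scalars is spherical. So in dimension three, a twist can be produced by removing first-order deformations alone.

A smooth connected variety has no non-trivial idempotent ideals. For the quotient $\cO_X \to \cO_S$ defined by a smooth very ample surface, the space $\Hom(I, \cO_S) = H^0(S, N_{S/X})$ is large. We remove it by restricting scalars on a line bundle $L$ which is obstructed along every first-order deformation of $S$, and we call such an $(S, L)$ a \emph{rigid pair}. The role of the finite dimensional algebra is now played by the ground field, so the resulting twists are those of Seidel and Thomas.

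Serre duality is used twice. Over $\CC$, it shows that $L$ is spherical as a sheaf on $X$. In characteristic $p$, it shows that any obstruction to lifting $L$ can be cancelled by moving $S$, even if $L$ is lifted as a sheaf twisted by a $p$th root of unity. The surface is then forced to ramify at $p$. This gives the following, from which Theorems \ref{intro not fg} and \ref{intro stab} are deduced.

\begin{thmx}[\ref{rigid is spherical}, \ref{large orbits}] \label{intro orbits}
Under Setup \ref{setup intro}, there is a very ample line bundle $H$ with the following property. For every finitely generated field of definition $k$ of $(X, H)$ and every $n$, there is a spherical sheaf whose support is a smooth member of $|H|$ with at least $n$ conjugates under $\Aut(\CC/k)$.
\end{thmx}

\subsection{Examples}

In \S\ref{sec: examples} we check by hand that on the Fermat quintic one may take $H = \cO(1)$. We also discuss a projective $G$-Hilbert scheme which has no deformations.

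\subsection{Connections to earlier work}

Projective varieties with discrete, non-finitely generated automorphism group were found by Lesieutre \cite{Le} and by Dinh and Oguiso \cite{DO}. These have non-trivial canonical class, whereas Theorem \ref{intro not fg} applies even to threefolds with no automorphisms.

The existence of rigid pairs is due to Voisin \cite{V1, V3}, and is our main input from complex geometry. She used them to prove that the Griffiths group of a general non-rigid Calabi--Yau threefold is not finitely generated \cite{V2}, extending a theorem of Clemens \cite{Cl}. Those arguments vary $X$ in moduli, while ours keeps $X$ fixed and varies a prime. Line bundles on Noether--Lefschetz surfaces are studied as objects of $\Db(X)$ in \cite{FT}.

The lifting in \S\ref{sec: lifting} is modelled on Gross's quasi-canonical liftings \cite{Gr}, and on the role of the Artin--Mazur formal Brauer group \cite{AM} in the deformation theory of ordinary K3 surfaces \cite{Ny}. The choice of prime follows an argument of Ogus \cite{Og}. Finally, the idea of separating components of $\Stab(X)$ by automorphisms of $\CC$ is Nordskova's \cite{No}. She permutes the lines on a quintic with algebraically independent coefficients, and Theorem \ref{intro orbits} is what allows us to drop all such assumptions.

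\section{Conventions and known results}

\subsection{Conventions}

A \emph{Calabi--Yau threefold} over a field is a smooth projective geometrically connected threefold with $\omega \cong \cO$ and $H^1(\cO) = 0$. By Serre duality, also $H^2(\cO) = 0$. We write $\Db(X)$ for the bounded derived category of coherent sheaves, and $\Knum(X)$ for its numerical Grothendieck group. Over $\CC$, the group $\Aut \Db(X)$ consists of the isomorphism classes of $\CC$-linear exact autoequivalences. Each of these is a Fourier--Mukai functor \cite{Or1}.

\subsection{Spherical twists} \label{sec: twists}

Under Setup \ref{setup intro}, an object $E$ is \emph{spherical} if $\Ext^i(E,E)$ is $\CC$ for $i = 0, 3$ and zero otherwise. By \cite{ST} there is then an autoequivalence $T_E$, with triangles
\[ \mathbf{R}\!\Hom(E, Y) \otimes E \to Y \to T_E(Y) \to^+ . \]
It satisfies $T_E(E) \cong E[-2]$, and its action on $H^*(X, \Q)$ depends only on the Mukai vector of $E$. Since $H^2(\cO_X) = 0$, the Lefschetz theorems show that $H^{\mathrm{even}}(X, \Q)$ is spanned by algebraic classes. So this action depends only on the class of $E$ in $\Knum(X)$.

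The twist around a sheaf remembers its support.

\begin{lemma} \label{points}
Let $E$ be a spherical sheaf with support $S$, and let $x \in X$ be a closed point.
\begin{enumerate}
\item If $x \notin S$, then $T_E(\cO_x) \cong \cO_x$.
\item If $x \in S$, then $\Hom(E[2n], T_E^{-n}(\cO_x)) \neq 0$ for all $n \in \Z$. In particular, $T_E(\cO_x) \not\cong \cO_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), $\mathbf{R}\!\Hom(E, \cO_x) = 0$. In case (2), applying $T_E^n$ identifies the given space with $\Hom(E, \cO_x) \neq 0$. The last claim follows by taking $n = 1$, since $\Hom(E[2], \cO_x) = 0$.
\end{proof}

\subsection{Noether--Lefschetz loci}

\begin{notation} \label{mu}
Let $\cX$ be smooth and projective of relative dimension three over a noetherian ring $R$. Let $S \subset \cX$ be a divisor which is smooth over $R$, with normal bundle $N$. The normal bundle sequence gives the Kodaira--Spencer map $\kappa \colon H^0(S, N) \to H^1(S, T_{S/R})$. For $\lambda \in H^1(S, \Omega^1_{S/R})$, set
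\[ \mu_\lambda \colon H^0(S, N) \to H^2(S, \cO_S), \qquad \xi \mapsto \kappa(\xi) \cup \lambda. \]
For a line bundle $L$ on $S$, let $c_1(L) \in H^1(S, \Omega^1_{S/R})$ be its image under $\dlog$, and put $\mu_L = \mu_{c_1(L)}$. These maps are natural with respect to base change.
\end{notation}

Over a field, $L$ extends to the first-order deformation of $S$ given by $\xi$ if and only if $\mu_L(\xi) = 0$ \cite[\S 3.3]{Se}. We need the following theorem of Voisin. It is the infinitesimal statement that she proves in order to obtain the integral Hodge conjecture for Calabi--Yau threefolds.

\begin{theorem}[{\cite{V3}, see also \cite{V1, Tot}}] \label{voisin}
Let $X$ be a smooth complex projective threefold with $\omega_X \cong \cO_X$ and $H^2(X, \cO_X) = 0$. Then there are a very ample line bundle $H$, a smooth surface $S \in |H|$ and a class $\lambda \in H^1(S, \Omega^1_S)$ such that $\mu_\lambda$ is surjective.
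\end{theorem}

\subsection{Frobenius on surfaces}

Write $\Fr$ for the absolute Frobenius in characteristic $p$. The next lemma is known. We include the proof, which follows Ogus \cite{Og} (see also \cite{BZ}).

\begin{lemma} \label{ogus}
Let $R$ be a finitely generated domain of characteristic zero. Let $\cS$ be smooth and projective over $R$, and suppose that its geometric fibres are connected surfaces with $H^1(\cO) = 0$ and $H^2(\cO) \neq 0$. Then, for infinitely many primes $p$, there is a homomorphism $R \to \overline{\F}_p$ such that $\Fr$ is not nilpotent on $H^2(\cO)$ of the corresponding fibre.
\end{lemma}
\begin{proof}
By the Nullstellensatz, $R$ maps to $\cO_F[1/d]$ for some number field $F$ and some $d \geq 1$, so we may assume that $R = \cO_F[1/d]$. Let $b$ be the second Betti number of $\cS_{\overline{F}}$, fix a prime $\ell > 2b$, and let $M$ be $H^2(\cS_{\overline{F}}, \Z_\ell)$ modulo torsion. Enlarge $F$ so that it contains the $\ell$th roots of unity and its absolute Galois group acts trivially on $M/\ell M$.

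Let $v \nmid \ell d$ be a prime of $F$ of degree one, with residue field $\F_p$, and let $a_v$ be the trace of geometric Frobenius at $v$ on $M$. Then $p \equiv 1$ and $a_v \equiv b$ modulo $\ell$. The odd Betti numbers vanish, so $\# \cS_v(\F_p) = 1 + a_v + p^2$. Thus $a_v$ is an integer, and $|a_v| \leq bp$ by \cite{De}. On the other hand, the congruence formula \cite{Fu} gives
\[ \# \cS_v(\F_p) \equiv \sum_i (-1)^i \operatorname{tr}\big(\Fr \mid H^i(\cS_v, \cO)\big) = 1 + \operatorname{tr}\big(\Fr \mid H^2(\cS_v, \cO)\big) \pmod p. \]
So if $\Fr$ is nilpotent on $H^2(\cS_v, \cO)$, then $a_v/p$ is an integer in $[-b, b]$ which is congruent to $b$ modulo $\ell$. Since $\ell > 2b$, this forces $a_v/p = b$.

Suppose that this happens for all but finitely many primes of degree one. These have density one, so by Chebotarev's theorem the character of $M \otimes \Q_\ell(1)$ is constant. Every composition factor of $M \otimes \Q_\ell$ is therefore $\Q_\ell(-1)$. This contradicts the Hodge--Tate decomposition \cite{Fa}, in which weight zero occurs with multiplicity $\dim H^2(\cO) > 0$.
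\end{proof}

\section{Spherical twists for rigid pairs}

In this section we construct spherical sheaves on an arbitrary Calabi--Yau threefold, and show that they cannot all be defined over one finitely generated field.

\subsection{Setting}

Let $S$ be a smooth divisor in a Calabi--Yau threefold over a field. By adjunction $N \cong \omega_S$, so Serre duality gives
\begin{equation} \label{duality}
\dim H^0(S, N) = \dim H^2(S, \cO_S).
\end{equation}
Hence each map $\mu_\lambda$ is injective if and only if it is surjective.

\begin{definition}
A \emph{rigid pair} $(S, L)$ on a Calabi--Yau threefold over a field consists of a smooth very ample divisor $S$ and a line bundle $L$ on $S$ such that $\mu_L$ is bijective.
\end{definition}

\begin{prop} \label{rigid is spherical}
Under Setup \ref{setup intro}, let $(S, L)$ be a rigid pair, with inclusion $i \colon S \to X$. Then $E = i_* L$ is spherical.
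\end{prop}
\begin{proof}
By Kodaira vanishing, $S$ is connected and $H^1(\cO_S) = 0$. In particular $\Hom(E,E) = \CC$. By Serre duality on $X$, it remains to show that $\Ext^1(E,E) = 0$. Equivalently, every flat deformation $\mathcal{E}$ of $E$ over $\CC[\epsilon]/(\epsilon^2)$ must be trivial.

By Nakayama's lemma $\mathcal{E}$ is locally generated by one element, so it is a line bundle on the subscheme $S'$ defined by its annihilator. Thus $S'$ is flat over $\CC[\epsilon]/(\epsilon^2)$, and is the deformation of $S$ given by some $\xi \in H^0(S,N)$. As $L$ extends to $S'$, we have $\mu_L(\xi) = 0$, and so $\xi = 0$. Therefore $\mathcal{E}$ is a deformation of $L$ on the fixed surface $S$. It is trivial because $H^1(\cO_S) = 0$.
\end{proof}

From now on, fix $H$ as in \ref{voisin}. The following is Green's standard argument \cite[\S 5.3]{V4}.

\begin{lemma} \label{one pair}
Under Setup \ref{setup intro}, there is a rigid pair $(S, L)$ with $S \in |H|$.
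\end{lemma}
\begin{proof}
Take $S$ and $\lambda$ as in \ref{voisin}. By \eqref{duality}, $\mu_\lambda$ is bijective. This is a Zariski open condition on $\lambda \in H^{1,1}(S)$, so we may take $\lambda$ to be real.

Let $D \subset |H|$ be a small ball around $S$, and identify $H^2(S_t, \R)$ with $H^2(S, \R)$ for $t \in D$. Since $H^1(\cO_X) = 0$, the tangent space to $D$ at $t$ is $H^0(S_t, N)$. Each $v \in H^2(S, \R)$ defines a holomorphic section $t \mapsto v^{0,2}_t$ of the bundle with fibres $H^2(S_t, \cO)$. At a zero of this section $v$ has type $(1,1)$, and by Griffiths' formula the derivative there is $\pm\mu_v$ \cite[\S 5.3]{V4}.

For $v = \lambda$, the section has a zero at $S$ with invertible derivative. By the implicit function theorem, it has a zero $t \in D$ with invertible derivative for every $v$ close to $\lambda$. Choose such a $v$ in $H^2(S, \Q)$. By the Lefschetz $(1,1)$ theorem, a non-zero multiple of $v$ is the class of a line bundle $L$ on $S_t$. Then $(S_t, L)$ is rigid.
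\end{proof}

\subsection{Rigid pairs in mixed characteristic} \label{sec: lifting}

The next goal is to lift a rigid pair from characteristic $p$ in a ramified way.

\begin{setup} \label{padic}
Let $p$ be an odd prime, let $\F = \overline{\F}_p$, and let $W$ be the ring of Witt vectors of $\F$, with fraction field $K_0$. Suppose given the following.
\begin{enumerate}
\item A smooth projective $W$-scheme $\cX$ whose fibres are Calabi--Yau threefolds. Write $X_0$ for the special fibre.
\item A very ample line bundle $\cH$ on $\cX$, with restriction $H_0$ to $X_0$, such that $H^0(\cX, \cH) \to H^0(X_0, H_0)$ is surjective.
\item A rigid pair $(S_0, L_0)$ on $X_0$ with $S_0 \in |H_0|$, such that $\Fr$ is not nilpotent on $H^2(S_0, \cO)$.
\end{enumerate}
\end{setup}

\begin{notation}
Let $\zeta$ be a primitive $p$th root of unity, and put $V = W[\zeta]$ and $K = K_0(\zeta)$. The extension $K/K_0$ is totally ramified of degree $p-1 \geq 2$, with uniformiser $\pi = \zeta - 1$. Set $V_m = V/\pi^{m+1}$, so that $V_0 = \F$.

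Let $\PP$ be the projective space of lines in the free $W$-module $H^0(\cX, \cH)$. A point of $\PP(V_m)$ lying over $[S_0]$ defines a divisor $S_m \subset \cX \otimes V_m$ which is smooth over $V_m$. Call this a \emph{lift of level $m$}. The lifts of level $m+1$ which extend a given $S_m$ form a non-empty torsor under the tangent space to $|H_0|$ at $S_0$. Since $H^1(\cO_{X_0}) = 0$, this tangent space is $H^0(S_0, N)$.
\end{notation}

A non-nilpotent $p$-linear endomorphism of a finite dimensional $\F$-vector space has a non-zero fixed vector. So we may fix
\[ 0 \neq \alpha \in H^2(S_0, \cO) \quad \text{with} \quad \Fr(\alpha) = \alpha. \]
By the Artin--Schreier sequence, $\alpha$ comes from $H^2_{\text{\'et}}(S_0, \Z/p)$. As $S_0$ is projective, \'etale cohomology agrees with \v{C}ech cohomology \cite[III.2.17]{Mi}. Hence there is an \'etale surjection $U_0 \to S_0$, with $U_0$ affine, such that $\alpha$ is represented by a locally constant \v{C}ech $2$-cocycle
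\[ a \colon U_0^{[3]} \to \Z/p. \]
Here $U_0^{[j]}$ is the $j$-fold fibre product over $S_0$. After refining $U_0$, we may also represent $L_0$ by a $1$-cocycle $g_0 \in \cO(U_0^{[2]})^\times$.

Given a lift $S_m$, the cover extends uniquely to an \'etale cover $U_m \to S_m$. Each $U_m^{[j]}$ is affine, so the \v{C}ech complex of this cover computes coherent cohomology. Write $\delta$ for the \v{C}ech differential, so that $\delta g = g_{23}\, g_{13}^{-1} g_{12}$ for a unit $g$ on $U_m^{[2]}$. Note that $\zeta^a$ is a well-defined unit on $U_m^{[3]}$ with $\delta(\zeta^a) = 1$.

\begin{definition}
A \emph{twisted cocycle} on $S_m$ is a unit $g_m \in \cO(U_m^{[2]})^\times$ which reduces to $g_0$ and satisfies $\delta g_m = \zeta^a$.
\end{definition}

Since $\zeta = 1$ in $V_0$, the unit $g_0$ is a twisted cocycle on $S_0$. The point of the next lemma is that twisting does not affect the way in which obstructions vary with the surface.

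\begin{lemma} \label{obstruction}
Under Setup \ref{padic}, let $g_m$ be a twisted cocycle on $S_m$. To each lift $S'$ of level $m+1$ extending $S_m$ one can attach a class $\ob(S') \in H^2(S_0, \cO)$ with the following properties.
\begin{enumerate}
\item $\ob(S') = 0$ if and only if $g_m$ extends to a twisted cocycle on $S'$.
\item If $S''$ differs from $S'$ by $\xi \in H^0(S_0, N)$, then $\ob(S'') = \ob(S') \pm \mu_{L_0}(\xi)$, with a sign depending only on conventions.
\end{enumerate}
Consequently, $g_m$ extends to a twisted cocycle on exactly one such lift.
\end{lemma}
\begin{proof}
Let $U' \to S'$ be the extended cover. By flatness, $\pi^{m+1} \cO_{S'} \cong \cO_{S_0}$. As $U'^{[2]}$ is affine, $g_m$ lifts to a unit $g'$ on it, and
\[ \delta g' = \zeta^a (1 + \pi^{m+1} c) \]
for a unique $c \in \cO(U_0^{[3]})$. Applying $\delta$ shows that $c$ is an additive cocycle. The other lifts of $g_m$ are the units $g'(1 + \pi^{m+1} e)$ with $e \in \cO(U_0^{[2]})$, and these replace $c$ by $c + \delta e$. So $\ob(S') = [c]$ is well defined and satisfies (1).

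For (2), let $U'' \to S''$ be the extended cover. Both $U'$ and $U''$ are smooth affine lifts of $U_m$, so there is a $V_{m+1}$-isomorphism $\phi \colon U'' \to U'$ extending the identity. The projections $\mathrm{pr}_i$ from the fibre products are \'etale. Hence, for $1 \leq i \leq j$, there is a unique isomorphism $\phi_i \colon U''^{[j]} \to U'^{[j]}$ which extends the identity and satisfies $\mathrm{pr}_i \circ \phi_i = \phi \circ \mathrm{pr}_i$. For $j = 2$ we have
\[ \phi_2^* = \phi_1^* + \pi^{m+1} \theta \]
for a vector field $\theta$ on $U_0^{[2]}$. This is the usual cocycle measuring the difference between $S''$ and $S'$ as abstract deformations, so it represents $\pm\kappa(\xi)$.

Now $g'' = \phi_1^* g'$ is a lift of $g_m$ to $U''^{[2]}$. On the triple product, $g''_{12} = \phi_1^* g'_{12}$ and $g''_{13} = \phi_1^* g'_{13}$, while
\[ g''_{23} = \phi_2^* g'_{23} = \phi_1^*(g'_{23}) \cdot \big(1 + \pi^{m+1} \langle \theta_{12}, \dlog (g_0)_{23} \rangle\big). \]
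Since $\zeta^a$ is locally a constant from $V_{m+1}$, it is preserved by $\phi_1^*$. Therefore
\[ \delta g'' = \zeta^a \Big(1 + \pi^{m+1} \big(c + \langle \theta_{12}, \dlog (g_0)_{23} \rangle\big)\Big). \]
The additional term represents $[\theta] \cup c_1(L_0)$, which proves (2). The final statement follows because $\mu_{L_0}$ is bijective.
\end{proof}

A twisted cocycle does not define a line bundle, but its $p$th power does.

\begin{theorem} \label{lifting}
Under Setup \ref{padic}, there is a rigid pair $(S_K, L_K)$ on $\cX \otimes K$, with $S_K \in |\cH \otimes K|$, such that the field of definition of the point $[S_K] \in \PP(K)$ over $K_0$ is $K$.
\end{theorem}
\begin{proof}
Starting from $(S_0, g_0)$, repeated use of \ref{obstruction} gives compatible lifts $S_m$ with compatible twisted cocycles $g_m$ for all $m$. The lifts define a point of $\PP(V)$, hence a divisor $S \subset \cX \otimes V$. It is flat and proper over $V$ with smooth special fibre, so it is smooth over $V$.

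We first construct the line bundle. Since $\delta(g_m^p) = \zeta^{pa} = 1$, \'etale descent gives compatible line bundles $L_m'$ on $S_m$ with cocycles $g_m^p$. By Grothendieck's existence theorem, they are the restrictions of a line bundle $L$ on $S$. Let $(S_K, L_K)$ be the generic fibre of $(S, L)$.

Next we show that this pair is rigid. As $\dlog \zeta^a = 0$ in $\Omega^1_{S_m/V_m}$, the form $\dlog g_m$ is a cocycle. By the theorem on formal functions, these cocycles define a class
\[ \lambda \in \varprojlim H^1(S_m, \Omega^1_{S_m/V_m}) = H^1(S, \Omega^1_{S/V}), \]
and by construction
\[ c_1(L) = p \lambda, \qquad \lambda|_{S_0} = c_1(L_0). \]
Consider $\mu_\lambda \colon H^0(S, N) \to H^2(S, \cO_S)$. Top cohomology commutes with base change, so $H^2(S, \cO_S) \otimes_V \F = H^2(S_0, \cO)$. The restriction $H^0(S, N) \to H^0(S_0, N)$ is surjective, because every element of the target comes from $H^0(X_0, H_0)$, and hence from $H^0(\cX, \cH)$. Since $\mu_{L_0}$ is surjective, Nakayama's lemma shows that $\mu_\lambda$ is surjective. After inverting $p$, so is $\mu_L = p\mu_\lambda$. By \eqref{duality}, $(S_K, L_K)$ is rigid.

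Finally, we determine the field of definition by looking at $S_1$. Since $p \in \pi^2 V$, the map $W \to V_1$ factors through $\F$, and $V_1 = \F[\pi]/(\pi^2)$. So there is a constant lift $S_0 \otimes_{\F} V_1$ of level one. On it we may lift $g_0$ by pulling back, and then
\[ \delta g_0 = 1 = \zeta^a (1 - \pi a). \]
Thus the constant lift has obstruction $-\alpha \neq 0$, and $S_1$ is not the constant lift.

Choose affine coordinates on $\PP$ over $W$, centred at a $W$-point lifting $[S_0]$. In these coordinates the constant lift is the origin of $V_1^{\dim |H_0|}$. Hence the coordinates of $[S]$ lie in $\pi V$, and at least one of them does not lie in $\pi^2 V$. That coordinate is a uniformiser of the totally ramified extension $K/K_0$, and so generates it.
\end{proof}

\subsection{Fields of definition} \label{sec: fields}

We now return to Setup \ref{setup intro}.

\begin{notation}
A \emph{field of definition} of $(X, H)$ is a finitely generated subfield $k \subset \CC$ together with a model of $(X, H)$ over $k$. Larger finitely generated subfields inherit the model. For any subfield $k \subset \CC$, write $\Gamma_k = \Aut(\CC/k)$.

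If $k$ is a field of definition, then each $\sigma \in \Gamma_k$ acts on the scheme $X$, on the set $|H|$, and on $\Db(X)$ by an exact $\sigma$-linear equivalence. We denote all these actions by $\sigma$. Clearly $\sigma$ takes rigid pairs to rigid pairs, and
\begin{equation} \label{conjugation}
\sigma(\cO_x) \cong \cO_{\sigma x}, \qquad \sigma \circ T_E \cong T_{\sigma E} \circ \sigma
\end{equation}
for all closed points $x$ and spherical objects $E$.
\end{notation}

\begin{theorem} \label{large orbits}
Under Setup \ref{setup intro}, let $k$ be a field of definition of $(X, H)$. For every $n$, there is a rigid pair $(S, L)$ with $S \in |H|$ such that the $\Gamma_k$-orbit of $S$ has at least $n$ elements.
\end{theorem}
\begin{proof}
Enlarging $k$ only shrinks the orbits, so we may assume that the rigid pair of \ref{one pair} is defined over $k$. We spread everything out. There is a finitely generated subring $R \subset k$ with fraction field $k$, together with models $\cX$, $\cH$, $\cS$, $\cL$ over $R$ of $X$, $H$ and the pair. After inverting an element of $R$, we may assume the following.
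\begin{enumerate}
\item $R$ is \'etale over a polynomial subring $\Z[x_1, \ldots, x_r]$.
\item $\cX$ and $\cS$ are smooth and projective over $R$ with geometrically connected fibres, $\omega_{\cX/R}$ is trivial, $\cH$ is very ample, and $\cS$ is cut out by a section of $\cH$.
\item All cohomology groups of $\cO_{\cX}$, $\cH$, $\cO_{\cS}$ and $N_{\cS/\cX}$ are free over $R$, and hence commute with base change.
\item $\mu_{\cL}$ is an isomorphism.
\end{enumerate}
Every fibre is then a Calabi--Yau threefold with a rigid pair. The surface in that pair has $H^1(\cO) = 0$, and by \eqref{duality} it has $\dim H^2(\cO) = \dim |H| > 0$. So by \ref{ogus} there are an odd prime $p > n$ and a homomorphism $s \colon R \to \F = \overline{\F}_p$ such that $\Fr$ is not nilpotent on $H^2(\cS_s, \cO)$.

We claim that $s$ lifts to an injective homomorphism $R \to W$. Each residue class of $W$ modulo $p$ is uncountable, so the elements $s(x_i)$ have lifts which are algebraically independent over $\Q$. By (1) and Hensel's lemma, the resulting map $\Z[x_1, \ldots, x_r] \to W$ extends to a lift $R \to W$ of $s$. Its kernel meets $\Z[x_1, \ldots, x_r]$ trivially. As the domain $R$ is algebraic over this subring, the kernel is zero.

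Thus $k$ embeds in $K_0$, and base change along $R \to W$ puts us in Setup \ref{padic}. Let $(S_K, L_K)$ be the rigid pair given by \ref{lifting}. The fields $\overline{K_0}$ and $\CC$ are both algebraically closed of transcendence degree $2^{\aleph_0}$ over $k$, so they are isomorphic over $k$. Such an isomorphism identifies $\cX \otimes \overline{K_0}$ with $X$, and turns $(S_K, L_K)$ into a rigid pair $(S, L)$ on $X$ with $S \in |H|$. It also identifies $\mathrm{Gal}(\overline{K_0}/K_0)$ with a subgroup of $\Gamma_k$. The orbit of $S$ under this subgroup has $[K : K_0] = p - 1 \geq n$ elements.
\end{proof}

\section{Applications to autoequivalence groups and stability manifolds}

Throughout this section we work under Setup \ref{setup intro}.

\subsection{Infinite generation}

We compare \ref{large orbits} with the following standard descent statement.

\begin{lemma} \label{descent}
Let $G \subset \Aut \Db(X)$ be a finitely generated subgroup. Then there is a field of definition $k$ such that $\Gamma_k$ acts trivially on $\Knum(X)$, and $\sigma \circ \Phi \cong \Phi \circ \sigma$ for all $\sigma \in \Gamma_k$ and $\Phi \in G$.
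\end{lemma}
\begin{proof}
Choose Fourier--Mukai kernels for finitely many generators of $G$, and finitely many objects whose classes generate $\Knum(X)$. These are bounded complexes of coherent sheaves, so they all descend to some field of definition $k$. Each $\sigma \in \Gamma_k$ preserves the Euler form, so it acts on $\Knum(X)$, and it fixes the chosen generators. Moreover, conjugating a Fourier--Mukai functor by $\sigma$ amounts to applying $\sigma$ to its kernel. So $\sigma$ commutes with the generators of $G$, and hence with all of $G$.
\end{proof}

\begin{theorem} \label{not fg}
Let $G \subset \Aut \Db(X)$ be a finitely generated subgroup. Then there are spherical sheaves $E$ and $E'$ such that $T_{E'}^{-1} T_E$ acts trivially on $H^*(X, \Q)$ and does not lie in $G$. In particular, $\Aut \Db(X)$ is not finitely generated.
\end{theorem}
\begin{proof}
Take $k$ as in \ref{descent}. By \ref{large orbits}, there is a rigid pair $(S, L)$ such that the $\Gamma_k$-orbit of $S$ has at least three elements. Choose $\sigma \in \Gamma_k$ with $S' = \sigma S \neq S$, and put $E = i_* L$ and $E' = \sigma E$. These sheaves are spherical by \ref{rigid is spherical}, and they have the same class in $\Knum(X)$. By \S\ref{sec: twists}, the autoequivalence $\Psi = T_{E'}^{-1} T_E$ acts trivially on cohomology.

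Consider the set of closed points
\[ M = \{ x \in X \mid \Psi(\cO_x) \not\cong \cO_x \} = \{ x \in X \mid T_E(\cO_x) \not\cong T_{E'}(\cO_x) \}. \]
By \ref{points}, $M$ is contained in $S \cup S'$, and it contains every closed point lying on exactly one of $S$ and $S'$. As these are distinct irreducible surfaces, the Zariski closure of $M$ is $S \cup S'$.

If $\Psi$ belonged to $G$, then it would commute with $\Gamma_k$, and so $M$ would be $\Gamma_k$-stable by \eqref{conjugation}. Then $\Gamma_k$ would permute the two irreducible components of $S \cup S'$. This contradicts the choice of $S$.
\end{proof}

\subsection{Components of the stability manifold}

Let $\Stab(X)$ be the space of locally finite numerical stability conditions on $\Db(X)$, and let
\[ \mathcal{Z} \colon \Stab(X) \to \Hom(\Knum(X), \CC) \]
send a stability condition to its central charge. The space $\Stab(X)$ is Hausdorff, and $\mathcal{Z}$ restricts on each connected component to a local homeomorphism into a linear subspace \cite[Corollary 1.3]{Br1}. By the Poincar\'e--Volterra theorem each component is second countable, so it meets each fibre of $\mathcal{Z}$ in a countable set. One may also impose the support property with respect to $\Knum(X)$. This selects a union of components preserved by all the functors below, and the proof is unchanged.

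The definition of $\Stab(X)$ does not use the $\CC$-linear structure beyond the Euler form. So $\Gamma_k$ acts on it by homeomorphisms, for any field of definition $k$ (see \cite{So}). As in \cite{No}, we compare this action with that of the spherical twists.

\begin{lemma} \label{fixes component}
Suppose that $\sigma \in \Gamma_k$ acts trivially on $\Knum(X)$ and fixes $\tau \in \Stab(X)$. Then $\sigma$ fixes every point of the connected component $\Sigma$ containing $\tau$.
\end{lemma}
\begin{proof}
The map $\sigma$ preserves $\Sigma$, and its fixed locus is closed because $\Sigma$ is Hausdorff. The fixed locus is also open in $\Sigma$, because $\mathcal{Z} \circ \sigma = \mathcal{Z}$ and $\mathcal{Z}$ is locally injective.
\end{proof}

We do not know that a given stability condition is fixed by some $\Gamma_k$. The following consequence of \ref{large orbits} makes this unnecessary.

\begin{lemma} \label{countable index}
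Let $k$ be a field of definition, and let $\Gamma' \subset \Gamma_k$ be a subgroup of finite or countable index. Then there are $\sigma \in \Gamma'$ and a rigid pair $(S, L)$ with $\sigma S \neq S$.
\end{lemma}
\begin{proof}
Let $k' \subset \CC$ be the compositum of the fields of definition over $k$ of the points $[S] \in |H|$, as $(S, L)$ runs through all rigid pairs with $S \in |H|$. By \ref{large orbits}, $k'$ is not a finite extension of $k$.

If $k'$ contains an element transcendental over $k$, then that element has uncountable $\Gamma_k$-orbit. Otherwise $k'/k$ is an infinite algebraic extension. It then has uncountably many $k$-embeddings into $\CC$, each of which extends to an element of $\Gamma_k$. In both cases $\Gamma_{k'}$ has uncountable index in $\Gamma_k$, so it does not contain $\Gamma'$.
\end{proof}

\begin{theorem} \label{components}
If $\Stab(X)$ is non-empty, then it has infinitely many connected components.
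\end{theorem}
\begin{proof}
Suppose that there are only finitely many components. Choose $\tau \in \Stab(X)$, and let $\Sigma$ be its component. By \ref{descent}, there is a field of definition $k$ such that $\Gamma_k$ acts trivially on $\Knum(X)$. The $\Gamma_k$-orbit of $\tau$ lies in one fibre of $\mathcal{Z}$, so it is countable. Applying \ref{countable index} to the stabiliser of $\tau$, we find $\sigma \in \Gamma_k$ and a rigid pair $(S, L)$ such that
\[ \sigma \tau = \tau \quad \text{and} \quad S' = \sigma S \neq S. \]
Put $E = i_* L$ and $E' = \sigma E$, which are spherical by \ref{rigid is spherical}.

Since $T_E$ permutes the finitely many components, there are arbitrarily large $n$ with $T_E^n \tau \in \Sigma$. For such $n$, \ref{fixes component} and \eqref{conjugation} give
\[ T_E^n \tau = \sigma T_E^n \tau = T_{E'}^n \sigma \tau = T_{E'}^n \tau. \]
Thus $T_{E'}^{-n} T_E^n$ fixes $\tau$. It therefore preserves the largest and smallest Harder--Narasimhan phases $\phi^{\pm}_\tau$ of every non-zero object.

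Choose a closed point $x \in S' \setminus S$. By \ref{points}(1) we have $T_{E'}^{-n} T_E^n (\cO_x) \cong T_{E'}^{-n}(\cO_x)$, and by \ref{points}(2) this object receives a non-zero map from $E'[2n]$. Hence
\[ \phi^+_\tau(\cO_x) = \phi^+_\tau\big(T_{E'}^{-n}(\cO_x)\big) \geq \phi^-_\tau(E') + 2n. \]
This is impossible for large $n$.
\end{proof}

\subsection{Two explicit threefolds} \label{sec: examples}

The only use of \ref{voisin} above was to supply the line bundle $H$. In examples, its conclusion can be checked directly.

\begin{example}
Let $X \subset \PP^4$ be the Fermat quintic $x_0^5 + \cdots + x_4^5 = 0$. We claim that one may take $H = \cO(1)$. Let $S$ be the section by a general hyperplane $x_4 = l$, where $l = \sum_{i=0}^3 b_i x_i$ and all $b_i \neq 0$. Then $S \subset \PP^3$ has equation $\sum_{i=0}^3 x_i^5 + l^5$ and Jacobian ring
\[ J = \CC[x_0, \ldots, x_3]/(x_i^4 + b_i l^4)_{0 \leq i \leq 3}. \]
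By Griffiths' description \cite[\S 6]{V4}, we have $H^0(S, N) = J_1$, $H^{1,1}_{\mathrm{prim}}(S) = J_6$ and $H^2(\cO_S) = J_{11}$. Moreover, $\mu_\lambda$ is multiplication by $\lambda l^4$, up to a non-zero scalar. The pairings $J_j \times J_{12-j} \to J_{12} \cong \CC$ are perfect, so $\mu_\lambda$ is bijective exactly when the symmetric form $(\xi, \eta) \mapsto \lambda l^4 \xi \eta$ on $J_1$ is non-degenerate. As $J_2 = \Sym^2 J_1$, every symmetric form arises from some $\lambda$, provided that $l^4 \colon J_2 \to J_6$ is injective.

To check injectivity, suppose that $q l^4 = \sum q_i (x_i^4 + b_i l^4)$ for quadrics $q, q_i$. Then $(q - \sum b_i q_i) l^4$ vanishes in $\CC[x_0, \ldots, x_3]/(x_0^4, \ldots, x_3^4)$, the cohomology ring of $(\PP^3)^4$. After rescaling the variables $l$ is an ample class, so hard Lefschetz gives $q = \sum b_i q_i$. Hence $\sum q_i x_i^4 = 0$, which forces all $q_i = 0$, and so $q = 0$.

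Therefore, by \ref{large orbits}, the Fermat quintic carries spherical sheaves supported on hyperplane sections with arbitrarily many conjugates over $\Q$.
\end{example}

\begin{example}
Let $C$ be the elliptic curve with an automorphism of order three fixing the origin. Let $G = \Z/3$ act diagonally on $Y = C^3$, and let $X = G\text{-}\mathrm{Hilb}(Y)$. At each of the $27$ fixed points, the action is that of the scalar subgroup of $\mathrm{SL}(3, \CC)$, whose twists are studied in \cite[\S 4.3]{Go}.

By \cite{BKR}, $X$ is a crepant resolution of $Y/G$, and it is derived equivalent to the sheaf of skew group algebras $\cO_Y \# G$. It satisfies Setup \ref{setup intro}, since $G$ preserves the volume form and $H^1(\cO_Y)^G = 0$. This threefold is well known to be rigid, so arguments which pass to a general deformation say nothing about it. Nevertheless, by \ref{not fg} the derived autoequivalence group of $X$, and hence that of $\cO_Y \# G$, is not finitely generated.
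\end{example}

\begin{thebibliography}{BKR}

\bibitem[AM]{AM} M. Artin and B. Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977), 87--131.

\bibitem[BB]{BB} A. Bayer and T. Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017), 75--124.

\bibitem[BZ]{BZ} F. Bogomolov and Yu. Zarhin, \emph{Ordinary reduction of K3 surfaces}, Cent. Eur. J. Math. 7 (2009), 206--213.

\bibitem[BO]{BO} A. Bondal and D. Orlov, \emph{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. 125 (2001), 327--344.

\bibitem[Br1]{Br1} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007), 317--345.

\bibitem[Br2]{Br2} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008), 241--291.

\bibitem[BKR]{BKR} T. Bridgeland, A. King and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001), 535--554.

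\bibitem[Cl]{Cl} H. Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES 58 (1983), 19--38.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem[DO]{DO} T.-C. Dinh and K. Oguiso, \emph{A surface with discrete and nonfinitely generated automorphism group}, Duke Math. J. 168 (2019), 941--966.

\bibitem[Fa]{Fa} G. Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. 1 (1988), 255--299.

\bibitem[FT]{FT} S. Feyzbakhsh and R. P. Thomas, \emph{An application of wall-crossing to Noether--Lefschetz loci}, with an appendix by C. Voisin, Q. J. Math. 72 (2021), 51--70.

\bibitem[Fu]{Fu} W. Fulton, \emph{A fixed point formula for varieties over finite fields}, Math. Scand. 42 (1978), 189--196.

\bibitem[Go]{Go} M. Godinho, \emph{Spherical twists for Gorenstein orders and $G$-Hilb}, arXiv preprint (May 2026).

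\bibitem[Gr]{Gr} B. H. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986), 321--326.

\bibitem[Le]{Le} J. Lesieutre, \emph{A projective variety with discrete, non-finitely generated automorphism group}, Invent. Math. 212 (2018), 189--211.

\bibitem[Li]{Li} C. Li, \emph{On stability conditions for the quintic threefold}, Invent. Math. 218 (2019), 301--340.

\bibitem[Mi]{Mi} J. S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem[No]{No} A. Nordskova, \emph{Disconnected $\Stab(X)$ and infinitely many braid group orbits}, preprint (2026), arXiv:2607.25391.

\bibitem[Ny]{Ny} N. O. Nygaard, \emph{The Tate conjecture for ordinary K3 surfaces over finite fields}, Invent. Math. 74 (1983), 213--237.

\bibitem[Og]{Og} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900, Springer, 1982, 357--414.

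\bibitem[Or1]{Or1} D. Orlov, \emph{Equivalences of derived categories and K3 surfaces}, J. Math. Sci. 84 (1997), 1361--1381.

\bibitem[Or2]{Or2} D. Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. 66 (2002), 569--594.

\bibitem[ST]{ST} P. Seidel and R. P. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001), 37--108.

\bibitem[Se]{Se} E. Sernesi, \emph{Deformations of algebraic schemes}, Springer, 2006.

\bibitem[So]{So} P. Sosna, \emph{Stability conditions under change of base field}, Math. Nachr. 285 (2012), 364--376.

\bibitem[Tod]{Toda} Y. Toda, \emph{On a certain generalization of spherical twists}, Bull. Soc. Math. France 135 (2007), 119--134.

\bibitem[Tot]{Tot} B. Totaro, \emph{The integral Hodge conjecture for 3-folds of Kodaira dimension zero}, J. Inst. Math. Jussieu 20 (2021), 1697--1717.

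\bibitem[V1]{V1} C. Voisin, \emph{Densit\'e du lieu de Noether--Lefschetz pour les sections hyperplanes des vari\'et\'es de Calabi--Yau de dimension 3}, Internat. J. Math. 3 (1992), 699--715.

\bibitem[V2]{V2} C. Voisin, \emph{The Griffiths group of a general Calabi--Yau threefold is not finitely generated}, Duke Math. J. 102 (2000), 151--186.

\bibitem[V3]{V3} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, in Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45, Math. Soc. Japan, 2006, 43--73.

\bibitem[V4]{V4} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
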